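\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand\ZZ{\mathbb Z}
\newcommand\QQ{\mathbb Q}
\newcommand\RR{\mathbb R}
\newcommand\CC{\mathbb C}
\newcommand\PP{\mathbb P}
\newcommand\surf{\mathbf S}
\newcommand\sw{\mathbf S_{\mathbf w}}
\newcommand\V{\mathcal V}
\newcommand\Q{\mathcal Q}
\newcommand\T{\mathcal T}
\newcommand\A{\mathcal A}
\newcommand\B{\mathcal B}
\newcommand\C{\mathcal C}
\newcommand\X{\mathcal X}
\DeclareMathOperator{\FQuad}{FQuad}
\DeclareMathOperator{\SBr}{SBr}
\DeclareMathOperator{\AJ}{AJ}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Stab}{Stab}
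\DeclareMathOperator{\wn}{wn}
\newcommand\head[1]{\par\medskip\noindent\textbf{#1.}\ }

\title[Abel--Jacobi map and zeros of arbitrary order]
{Moduli spaces of quadratic differentials:\\ Abel--Jacobi map and zeros of arbitrary order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For framed quadratic differentials with simple zeros and a higher order pole, Qiu identified the fundamental group of the moduli space with the kernel of an Abel--Jacobi map. We prove this for zeros of arbitrary orders, in any genus $g$, as soon as there are at least $\min\{2g+2,16\}$ zeros. As an application, every projectivized stratum of holomorphic Abelian differentials with at least $16$ zeros, of any orders, has a framed mapping class group as its orbifold fundamental group.

We also show that these strata are never aspherical in positive genus. In particular, the principal component of the stability space of the 3-Calabi--Yau category of a decorated marked surface with punctures is contractible if and only if the genus is zero. Finally, for $g\ge3$, the first non-zero higher homotopy group of the principal stratum of holomorphic quadratic differentials is $\pi_{2g-4}$.
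\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

%=========================================================
\section{Introduction}
%=========================================================
\subsection{Topology of strata of differentials}

Kontsevich and Zorich \cite{KZ} conjectured that the components of strata of differentials are $K(\pi,1)$ spaces for groups commensurable with mapping class groups. This raises two questions about a stratum: what is its fundamental group, and is its universal cover contractible?

\head{Fundamental groups}
The orbifold fundamental group of a projectivized stratum maps to the mapping class group of the surface punctured at the singularities. The image preserves the homotopy class $\lambda$ of the horizontal line field, so it lies in the \emph{framed mapping class group} $\Mod[\lambda]$. Calderon--Salter \cite{CS} proved surjectivity for non-hyperelliptic holomorphic Abelian strata with $g\ge5$. The kernel is harder to control, and is non-trivial for some strata of low genus \cite{Waj,Gi}.

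Outside the hyperelliptic case, the injectivity theorems in unbounded genus that we know of require many simple zeros. King--Qiu \cite{KQ} treat simple zeros and higher order poles, and Qiu \cite{Q} adds double poles. Salter \cite{Sal} treats holomorphic Abelian strata. His range, as recorded in \cite{CHQY2}, is $g\ge D+\max\{r+4,7\}$, where $r$ is the number of non-simple zeros and $D$ is their total order. It forces at least $g+5$ simple zeros. For meromorphic differentials with higher order zeros, So \cite{So} computes presentations in genus zero with four singularities and asks what happens in positive genus.

\head{Weighted Abel--Jacobi maps}
Let $\sw$ be a weighted decorated marked surface with punctures (weighted DMSp). Its decorations $Z_1,\dots,Z_n$ stand for zeros of orders $k_1,\dots,k_n\ge1$, its punctures for double poles and its boundary components for higher order poles. Write $S$ for the underlying compact surface. Let $\FQuad(\sw)$ be the moduli space of $\sw$-framed differentials. Let $\FQuad_{\mathbf w}(\surf)$ be the version in which the framing ignores the decorations.

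The surface braid group $\SBr(\sw)$ consists of the braids in the punctured surface that permute only decorations of equal weight. If $p_i$ is the strand starting at $Z_i$, the \emph{weighted Abel--Jacobi map} is
\[
 \AJ\colon\SBr(\sw)\to H_1(S),\qquad (p_i)\mapsto\Big[\sum k_ip_i\Big].
\]
Our main result is the following (Theorem~\ref{thm:mero} and Proposition~\ref{pp:equiv}).

\begin{theorem}\label{thm:1}
Let $\sw$ be a weighted DMSp of genus $g$ with non-empty boundary and $n$ decorations, and put $d=\gcd(k_1,\dots,k_n)$. Suppose that $g=0$ or
\[
 n\ge\min\{2g+2,\,16\}.
\]
Then every component $\FQuad^\circ_{\mathbf w}(\surf)$ fits into a short exact sequence
\begin{equation}\label{eq:ses}
 1\to\pi_1\FQuad^\circ_{\mathbf w}(\surf)\to\SBr(\sw)\xrightarrow{\ \AJ\ }d\cdot H_1(S)\to1 .
\end{equation}
Moreover, all components of $\FQuad(\sw)$ are simply connected, and
\[
 \pi_0\FQuad(\sw)\cong H_1(S),\qquad \pi_0\FQuad_{\mathbf w}(\surf)\cong H_1(S;\ZZ/d).
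\]
\end{theorem}

The case $k_1=\dots=k_n=1$ is \cite[Thm.~1.1]{Q}. There our hypothesis holds for every DMSp except one: the unpunctured torus with one boundary component and one marked point. For that surface the sequence \eqref{eq:ses} is in fact not exact (Proposition~\ref{pp:torus}), so it has to be excluded from \cite[Thms.~1.1 and 1.2]{Q}. The same example shows that the bound $n\ge4$ is optimal in genus one.

\head{Strata without higher order poles}
For any signature, let $\V(\lambda)$ be the \emph{marked stratum}. This is the locus in Teichm\"uller space carrying a quadratic differential whose horizontal line field is homotopic to $\lambda$. An Abelian differential is regarded as a quadratic one by squaring. We prove the following (Theorems~\ref{thm:Lef} and~\ref{thm:ab}).

\begin{theorem}\label{thm:2}\
\begin{enumerate}
\item If the signature has $n$ zeros, or $n$ poles, then $\V(\lambda)$ is $(n-2g-1)$-connected.
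\item For holomorphic Abelian differentials with at least $16$ zeros, of any orders, $\V(\lambda)$ is $1$-connected.
\end{enumerate}
Hence in case (2), and in case (1) with $n\ge2g+2$, the monodromy identifies the orbifold fundamental group of the projectivized stratum component with $\Mod[\lambda]$.
\end{theorem}

Part (2) needs no simple zero at all, and it contains the range of \cite{Sal} for $g\ge11$. Part (1) applies to the principal stratum of holomorphic quadratic differentials for $g\ge3$, where the Abel--Jacobi map was considered by Walker \cite{Wal}.

\head{$K(\pi,1)$-conjecture and categorification}
It was expected in \cite{Q} that the strata with simple zeros considered there are aspherical. Chen--Huang--Qiu--Yu found counterexamples in genus one \cite{CHQY1}. In \cite{CHQY2} they found more, including the principal Abelian strata for $g\ge3$ and the quadratic strata of signature $(1^{4g-4+t},-t)$ for $g\ge3$ and odd $t\ge3$. They also announce non-asphericity of all non-hyperelliptic Abelian strata in large genus. We prove a statement with no condition on the signature (Theorem~\ref{thm:Stein}).

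\begin{theorem}\label{thm:3}
If $g\ge1$, then no marked stratum $\V(\lambda)$ is contractible. Consequently, a stratum component of positive genus whose fundamental group is computed by Theorem~\ref{thm:1} or~\ref{thm:2} is not a $K(\pi,1)$.
\end{theorem}

For a DMSp with simple zeros, the principal component $\Stab^\circ$ of the stability space of the associated 3-Calabi--Yau category is isomorphic to a component of $\FQuad(\sw)$, by \cite[Thm.~1.1]{CHQ}. So the contractibility question of \cite{Q} has a complete answer.

\begin{corollary}\label{cor:stab}
For a DMSp of genus $g$ with $n$ simple zeros, $\Stab^\circ$ is $(n-2g-1)$-connected. It is contractible if and only if $g=0$.
\end{corollary}

Finally, the range in Theorem~\ref{thm:2}(1) is attained in every genus $g\ge3$ (\S\ref{sec:principal}).

\begin{theorem}\label{thm:4}
For $g\ge3$, the stratum of holomorphic quadratic differentials with $4g-4$ simple zeros has $\pi_i=0$ for $1<i<2g-4$, and $\pi_{2g-4}\otimes\QQ\ne0$.
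\end{theorem}

\head{What remains open}
One would like the full list of strata for which \eqref{eq:ses} is exact. We obtain it for simple zeros, but not in general. For $g\ge2$ we do not decide the cases with fewer than $\min\{2g+2,16\}$ zeros, and we do not claim that $16$ is optimal. When there is no higher order pole, we obtain a bound independent of $g$ only for holomorphic Abelian differentials.

\subsection{Techniques}

\head{A Lefschetz theorem}
On a fixed curve, the marked stratum is a fibre of a lifted Abel--Jacobi map with contractible domain. This point of view goes back to Veech \cite{V}. The map is not a fibration, but we show in \S\ref{sec:Lef} that it behaves like one in a range of degrees. For fundamental groups of linear systems, related arguments appear in \cite{DL,Sh,Sal}.

\head{Cutting along trajectories}
Cutting along a horizontal strip simplifies the surface and keeps all the zeros. This replaces the flip groupoids of \cite{KQ,Q} by an induction over a complex of graded arcs. We prove that this complex is simply connected for $g\ge8$ (\S\ref{sec:complex}). The Lefschetz theorem handles $g\le7$, whence the number $16=2\cdot7+2$. For holomorphic differentials we first cut along closed transversals (\S\ref{sec:ab}). These are admissible curves in the sense of \cite{CS}.

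\head{Obstructions to asphericity}
Theorem~\ref{thm:3} compares the rank of an abelian group with the dimension of a Stein manifold. A comparison of this kind is used for hyperplane arrangements in \cite{CHQY1}. Theorem~\ref{thm:4} detects a sphere by intersecting it with the locus of products of two Abelian differentials.

\subsection*{Convention}
\begin{itemize}
\item For $r\ge-1$, an $r$-connected space is non-empty. A map is $r$-connected if it is bijective on $\pi_i$ for $i<r$ and surjective on $\pi_r$.
\item Arcs, curves and isotopies avoid the decorations. A \emph{system} is a collection of simple arcs or curves with disjoint interiors. It is \emph{non-separating} if its complement is connected. Cutting along such a system with $j$ elements lowers the genus by at most $j$.
\item Singularities are labelled, except in $\FQuad_{\mathbf w}(\surf)$.
\end{itemize}

%=========================================================
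\section{Gradings and topological Abel--Jacobi maps}
%=========================================================
\subsection{Marked strata}

A \emph{signature} is a non-empty tuple $(k_1,\dots,k_N)$ of non-zero integers with sum $4g-4$. We assume $2g-2+N>0$. Fix a closed oriented surface of genus $g$ with $N$ points. A \emph{free grading} is a homotopy class $\lambda$ of line fields on the complement of these points, with index $-k_i/2$ at the $i$th point. Free gradings form a torsor under the first cohomology of the closed surface.

The \emph{winding number} $\wn(x)\in\ZZ$ of an oriented curve counts the half-turns of its tangent line relative to $\lambda$. Winding numbers determine $\lambda$. We use two standard facts.
\begin{enumerate}
\item[(W1)] For a Dehn twist, $\wn(T_cx)=\wn(x)+\langle x,c\rangle\wn(c)$. By the Euclidean algorithm, every one-holed torus therefore contains a non-separating simple closed curve with $\wn=0$.
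\item[(W2)] An oriented band sum of $x$ and $c$ has winding number $\wn(x)+\wn(c)\pm2$. One sign occurs when the band is attached on the left of both, and the other when it is attached on the right of both.
\end{enumerate}

The marked stratum $\V(\lambda)\subset\T_{g,N}$ is a closed complex submanifold of Teichm\"uller space. It has codimension $g$, or $g-1$ for squares of holomorphic Abelian differentials \cite{V,BCGGM}. The quotient $\V(\lambda)/\Mod[\lambda]$ is a union of components of the projectivized stratum. If $\V(\lambda)$ is $1$-connected, the quotient is thus a single component, with orbifold fundamental group $\Mod[\lambda]$. For $g=0$ we have $\V(\lambda)=\T_{0,N}$.

\subsection{Weighted DMSp}

A weighted DMSp consists of a compact connected oriented surface $S$ of genus $g$ with $b$ boundary components, together with:
\begin{itemize}
\item a set $M\subset\partial S$ of $m$ marked points, meeting every boundary component;
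\item a set $P$ of $p$ punctures;
\item a set $\Delta$ of $n\ge1$ decorations, with weights $k_i\ge1$ and $\sum k_i=4g-4+2b+m+2p$.
\end{itemize}
We allow $b=0$, for use in \S\ref{sec:ab}. A boundary component with $m_j$ marked points stands for a pole of order $m_j+2$.

A \emph{framing} of a differential is an isotopy class of diffeomorphisms from $S$ to the real blow-up at the higher order poles. It must take $M$ to the asymptotic horizontal directions, $P$ to the double poles and $\Delta$ to zeros of the given orders. For a disc with one decoration and no puncture, $\FQuad(\sw)$ is a point, and we discard this case.

The horizontal line field extends to the blow-up. It is normal to the boundary at $M$ and makes one half-turn along each boundary segment. Fix such a field along $\partial S$. A \emph{grading} is an extension $\lambda$ of it to $S\setminus(\Delta\cup P)$ that has index $-k_i/2$ at $Z_i$ and is radial near $P$. Homotopies are taken relative to $\partial S$. For $b\ge1$, the homotopy classes of gradings form a torsor under $H^1(S,\partial S)\cong H_1(S)$.

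Let $\Q(\lambda)$ be the space of framed differentials together with a homotopy, up to homotopy, from $\lambda$ to the horizontal line field. For $b\ge1$ such a homotopy is unique if it exists. In that case
\[
 \FQuad(\sw)=\coprod_{[\lambda]}\Q(\lambda).
\]

\begin{lemma}\label{lem:bundle}
Let $\bar\lambda$ be the free grading underlying $\lambda$. Then $\Q(\lambda)\to\V(\bar\lambda)$ is a principal $\CC$-bundle, and hence a homotopy equivalence.
\end{lemma}
\begin{proof}
Let $t\in\CC$ multiply $\phi$ by $e^{2\pi it}$, carrying the framing and the homotopy along. A point of $\V(\bar\lambda)$ determines $\phi$ up to a scalar. So we must check that $\ZZ\subset\CC$ acts simply transitively on the remaining data.

For $b=0$, the data is the homotopy, and the claim is clear. For $b\ge1$, the framings of $\phi$ inducing the given marking form a torsor under $\ZZ^b$. The $j$th generator rotates the $j$th boundary component by one marked point, and it changes the grading by the class of that component. These classes generate the kernel of $H^1(S,\partial S)\to H^1(S)$, and the only relation is that their sum vanishes. Thus the framings with grading $\lambda$ form one orbit of $(1,\dots,1)$, which acts as $t=\pm1$.
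\end{proof}

\begin{proposition}\label{pp:equiv}
Let $b\ge1$. The conclusions of Theorem~\ref{thm:1} hold if every $\Q(\lambda)$ is $1$-connected. Conversely, \eqref{eq:ses} fails for some component if some $\Q(\lambda)$ has a component that is not simply connected.
\end{proposition}
\begin{proof}
The map $\FQuad(\sw)\to\FQuad_{\mathbf w}(\surf)$ is a Galois covering with group $\SBr(\sw)$. The kernel of the monodromy is therefore the fundamental group of a component upstairs, which gives the converse.

Pushing $Z_i$ across a curve, or across an arc between marked points, changes its winding number by $\pm k_i$. So a braid $\beta$ translates gradings by $\pm\AJ(\beta)$. The stabilizer of each grading is $\ker\AJ$, and the image of $\AJ$ is $d\cdot H_1(S)$. If all $\Q(\lambda)$ are $1$-connected, the components of $\FQuad_{\mathbf w}(\surf)$ are the spaces $\Q(\lambda)/\ker\AJ$, one for each orbit of gradings. The first claim follows.
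\end{proof}

%=========================================================
\section{A Lefschetz theorem for the Abel--Jacobi map}\label{sec:Lef}
%=========================================================
\subsection{Approximate fibrations}

A \emph{Serre microfibration} is a map along which homotopies of discs can be lifted for a short time. Submersions are examples.

\begin{lemma}[{Weiss; \cite[Prop.~2.6]{GRW}}]\label{lem:Weiss}
A Serre microfibration with $r$-connected fibres is $(r+1)$-connected.
\end{lemma}

\begin{lemma}\label{lem:local}
Let $h\colon E\to\RR^D$ be a submersion, let $r\ge0$, and write $E_V=h^{-1}(V)$. Suppose that every point of $\RR^D$ has an open neighbourhood $V$ and a closed submanifold $E'\subset E_V$ such that
\begin{itemize}
\item $h|_{E'}$ is a submersion and a trivial bundle over $V$;
\item $E'_c\to E_c$ is $r$-connected for all $c\in V$.
\end{itemize}
Then $E_c\to E$ is $r$-connected for every $c$.
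\end{lemma}
\begin{proof}
Let $V'\subset V$ be an open box. Consider the space of paths that lie in a single fibre over $V'$ and end in $E'$. It is homotopy equivalent to $E'_{V'}$. The initial point map to $E_{V'}$ is a Serre microfibration: since $h$ and $h|_{E'}$ are submersions, a compact family of such paths can be transported to nearby fibres, preserving $E'$. Its fibres are the homotopy fibres of $E'_c\to E_c$. By Lemma~\ref{lem:Weiss}, $E'_{V'}\to E_{V'}$ is $r$-connected. Since $E'_c\simeq E'_{V'}$, it follows that $E_c\to E_{V'}$ is $r$-connected for all $c\in V'$.

Call an open box \emph{good} if $E_c\to E_{V'}$ is $r$-connected for all sub-boxes $V'$ and all $c\in V'$. We have shown that small boxes are good. Suppose a box is the union of two overlapping good boxes $V_1$ and $V_2$. Then $E_{V_1\cap V_2}\to E_{V_2}$ is $r$-connected, and hence so is its homotopy pushout $E_{V_1}\to E_{V_1\cup V_2}$. The same holds with the indices exchanged, and after intersecting with any sub-box. So the union is good. By subdivision all bounded boxes are good, and the lemma follows by exhaustion.
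\end{proof}

\subsection{Connectivity of marked strata}

\begin{theorem}\label{thm:Lef}
If $n$ entries of the signature have the same sign, then $\V(\lambda)$ is $(n-2g-1)$-connected.
\end{theorem}
\begin{proof}
We may assume $g\ge1$ and $r=n-2g\ge0$. Let the entries be $k_1,\dots,k_n$. Fix a point of $\T_{g,N-n}$, that is, a marked curve $X$ with the set $\Sigma$ of the other singularities. Note that $\Sigma\ne\emptyset$ if $g=1$.

Let $C$ be the space of $n$ distinct ordered points in $X\setminus\Sigma$. Its universal cover $E$ is contractible, and is the fibre of $\T_{g,N}\to\T_{g,N-n}$. Consider
\[
 a\colon X^n\to\operatorname{Pic}(X),\qquad z\mapsto\textstyle\sum k_iz_i,
\]
and a lift $h\colon E\to H^0(K_X)^*$ of $a|_C$.

\emph{Step 1: the fibres of $h$ are $(r-1)$-connected.}
Stratify $X^n$ according to which coordinates agree with each other or with points of $\Sigma$. On a stratum, $a$ is a weighted sum of the distinct free points. The weights are non-zero, because the $k_i$ have the same sign. So $a$ fails to be submersive on the stratum exactly where some non-zero holomorphic $1$-form vanishes at all the free points.

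These critical points form a closed algebraic set $B$. A $1$-form up to scale accounts for only finitely many of them, so $\dim B\le g-1$. Since $n>2g-2$, we have $B\cap C=\emptyset$. Thus $h$ is a submersion, and $F_c=a^{-1}(c)\cap C$ is smooth of pure dimension $n-g$.

Embed $X^n$ in a projective space and fix $c_0$. A general linear subspace $H$ of codimension $g$ misses $B$, and is transverse to the intersections of $a^{-1}(c_0)\setminus B$ with the strata. By compactness, the transversality persists for $c$ in a ball $V$ around $c_0$. By Thom's first isotopy lemma, the spaces $F_c\cap H$ form a trivial bundle over $V$.

We apply the Lefschetz theorem of \cite[Part~II, \S1.2]{GM}. It states that, for a smooth connected quasi-projective variety $F$ and a sufficiently small neighbourhood $H_\delta$ of $H$, the map $F\cap H_\delta\to F$ is $(\dim F-\operatorname{codim}H)$-connected. For the components of $F_c$, transversality to all strata lets us replace $H_\delta$ by $H$. Thus $F_c\cap H\to F_c$ is $r$-connected for all $c\in V$.

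This property passes to covers. So Lemma~\ref{lem:local} applies, with $E'$ the preimage of $H$. As $E$ is contractible, Step 1 follows.

\emph{Step 2: $E\cap\V(\lambda)$ is one fibre of $h$.}
The points of $E$ carrying a differential of the given signature form the preimage under $h$ of a coset of the period lattice $H_1(X)$. Join two of them, with differentials $\phi_0$ and $\phi_1$, by a path $z(t)$.

As in the proof of Abel's theorem \cite[\S20]{Fo}, choose a continuous family of weak solutions $f_t$ of the divisors $\sum k_i(z_i(t)-z_i(0))$, with $f_0=1$. For every holomorphic $1$-form $\omega$,
\[
 \big(h(z(1))-h(z(0))\big)(\omega)=\frac1{2\pi i}\int_X d\log f_1\wedge\omega .
\]
Write $\phi_1=uf_1\phi_0$ with $u\colon X\to\CC^*$ smooth. The line fields of $f_t\phi_0$ transport the free grading along the path. So $[u]\in H^1(X;\ZZ)$ is the difference of the two free gradings. Since $uf_1$ is meromorphic, the right hand side above equals $-\frac1{2\pi i}\int_X d\log u\wedge\omega$.

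Hence the difference of the values of $h$ is Poincar\'e dual, up to sign, to the difference of the free gradings. All fibres of $h$ are non-empty by Step 1. So the points of the coset correspond bijectively to free gradings.

\emph{Step 3.}
Since $h$ is a submersion for every $(X,\Sigma)$, the map $\V(\lambda)\to\T_{g,N-n}$ is a submersion. Its fibres are $(r-1)$-connected and its base is contractible. Lemma~\ref{lem:Weiss} completes the proof.
\end{proof}

%=========================================================
\section{Complexes of graded arcs and curves}\label{sec:complex}
%=========================================================
\subsection{A gluing lemma}

Let $X$ be a manifold or a simplicial complex, and let $K$ be a simplicial complex. Suppose we are given open subsets (or subcomplexes) $X_\sigma\subset X$ for the simplices $\sigma$ of $K$, with $X_\tau\subset X_\sigma$ whenever $\sigma\subset\tau$.

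An \emph{itinerary} of a loop in $X$ is a cyclic decomposition of it into paths $\gamma_i\subset X_{v_i}$, possibly constant. We require that $\{v_i,v_{i+1}\}$ is a simplex and that $\gamma_i$ ends in $X_{\{v_i,v_{i+1}\}}$.

\begin{lemma}\label{lem:glue}
Assume that every component of $X$ meets some $X_v$.
\begin{enumerate}
\item Suppose that $K$ is connected and $X_\sigma\ne\emptyset$ for $\dim\sigma\le1$. If a continuous map sends each $X_v$ into one component of its target, then it sends $X$ into one component.
\item Suppose that $K$ is $1$-connected, that $X_\sigma$ is connected for $\dim\sigma\le1$ and non-empty for $\dim\sigma\le2$, and that every loop is freely homotopic to one with an itinerary. Then $X$ is connected, and $\pi_1X$ is normally generated by the images of the groups $\pi_1X_v$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) is immediate and gives the connectedness in (2). Let $\hat X\to X$ be the Galois covering defined by the normal subgroup in (2). It is trivial over each $X_v$.

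For an edge $\{v,v'\}$, restriction to the connected set $X_{\{v,v'\}}$ identifies the sections over $X_v$ with those over $X_{v'}$. These identifications commute around each triangle $\sigma$, as one sees at a point of $X_\sigma$. Since $K$ is $1$-connected, we can choose sections over all $X_v$ that agree along all edges. A loop with an itinerary then lifts to a loop. Hence $\hat X=X$.
\end{proof}

\subsection{Tethered chains}

Let $F$ be a compact connected oriented surface of genus $g$, and let $s\subset\partial F$ be an interval. A \emph{tethered chain} is a pair of simple closed curves crossing once, together with an arc joining the pair to $s$. Cutting along it leaves a connected surface of genus $g-1$. By Hatcher--Vogtmann \cite[\S5]{HV}, the complex of disjoint tethered chains is $(g-3)/2$-connected. So it is non-empty for $g\ge1$, connected for $g\ge3$ and simply connected for $g\ge5$.

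Let $\X$ be a simplicial complex whose simplices are isotopy classes of non-separating systems missing the interior of $s$. The vertices may carry extra labels. For a collection $\tau$ of disjoint tethered chains, let $\X_\tau$ consist of the simplices that can be made disjoint from $\tau$. We say that $\X$ \emph{has cones} if, whenever $\tau'$ is obtained from $\tau$ by adding two tethered chains, there is a vertex $v$ with $v*\X_{\tau'}\subset\X_\tau$.

\begin{proposition}\label{pp:cone}
Let $k\in\{-1,0,1\}$. If $\X$ has cones and $g\ge3k+5$, then $\X$ is $k$-connected.
\end{proposition}
\begin{proof}
Put $h=g-|\tau|$. We show that $\X_\tau$ is $k$-connected for $h\ge3k+5$. For $k=-1$, the cone point suffices.

For the other cases we apply Lemma~\ref{lem:glue} to $X=\X_\tau$. Here $K$ is the complex of tethered chains on $F$ cut along $\tau$, and $X_\sigma=\X_{\tau\cup\sigma}$.

If $h\ge4$, the hypotheses of Lemma~\ref{lem:glue}(1) hold by the case $k=-1$. Now let $h\ge5$. Each $\X_{\tau\cup\{t,t'\}}$ lies in a cone in $\X_\tau$. Applying (1) to $\X_{\tau\cup t}$ shows that it lies in one component of $\X_\tau$. Applying (1) to $\X_\tau$ then shows that $\X_\tau$ is connected.

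If $h\ge7$, then $K$ is $1$-connected, and the conditions on $X_\sigma$ in Lemma~\ref{lem:glue}(2) hold by the cases $k\le0$. Let $x_0,x_1,\dots$ be an edge loop in $\X_\tau$. Choose a tethered chain $t_i$ disjoint from $x_i\cup x_{i+1}$. Join $t_{i-1}$ to $t_i$ by an edge path of tethered chains disjoint from $x_i$. This is possible because the complement of $\tau\cup x_i$ has genus at least $3$. We obtain an itinerary.

For $h\ge8$ we can therefore apply (2) both to $\X_\tau$ and to each $\X_{\tau\cup t}$. So $\pi_1\X_\tau$ is normally generated by loops in the subcomplexes $\X_{\tau\cup\{t,t'\}}$. Each of these lies in a cone.
\end{proof}

\subsection{Graded arcs and curves}

Let $\lambda$ be a grading of a weighted DMSp. Arcs end in $M\cup P$. We take them normal to the boundary and radial at punctures, so that their winding numbers are integers.

A \emph{graded arc} is an arc $a$ from $x$ to $y$ with integer \emph{tags} $t(x)$ and $t(y)$ such that
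\[
 \wn(a)=t(y)-t(x).
\]
Tags at points of $M$ must be zero, and the two tags must agree if $x=y$. In a system of graded arcs, all tags at a common puncture must agree.

A \emph{graded curve} is a simple closed curve $c$ with a homotopy, up to homotopy, from $\lambda|_c$ to a line field transverse to $c$. Such a homotopy exists exactly when $\wn(c)=0$.

\begin{proposition}\label{pp:complexes}
Let $k\in\{-1,0,1\}$ and $g\ge3k+5$. The following complexes of non-separating systems are $k$-connected.
\begin{enumerate}
\item The complex $\A$ of graded arcs, if $\partial S\ne\emptyset$.
\item The complex $\C$ of graded curves.
\item The complex $\B(x,y)$ of graded arcs from $x$ to $y$ with tags zero. Here $x\neq y$ are punctures such that all arcs from $x$ to $y$ have even winding number.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $F$ be $S$ with small discs around $\Delta\cup P$ removed.

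(1) Let $s$ be a boundary segment, with ends $x,y\in M$. Pushed into the interior, it has even winding number. Given $\tau\subset\tau'$ as above, we work in a thin neighbourhood of $s\cup\tau'$, cut along $\tau$. This is a surface of genus two. By (W1) it contains curves $c_1$ and $c_2$ of winding number zero, one near each new chain.

Start with the arc from $x$ to $y$ that runs parallel to $s$ and around $\tau$. Its winding number is even. Take its band sum with $c_1$. The resulting arc and $c_2$ form a non-separating system. So we can take a further band sum with a copy of $c_2$, on whichever side we like, and we can repeat this. By (W2), each repetition changes the winding number by $+2$ or $-2$, as we choose.

We arrive at an arc $v$ with $\wn(v)=0$. It is disjoint from every simplex of $\A_{\tau'}$. It meets a curve dual to $c_1$ an odd number of times, so adding $v$ to such a simplex keeps it non-separating. Thus $\A$ has cones, and Proposition~\ref{pp:cone} applies.

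(2) Take $s$ on the circle around a decoration. The curve $c_1$, with any grading, is a cone point.

(3) We use Harer's theorem \cite[Thm.~1.4]{Har}, cf.\ \cite[\S4]{Wah}. Take two disjoint non-empty finite sets in the boundary of a connected surface of genus $h$. Then the complex of non-separating systems of arcs from one set to the other is at least $(2h-2)$-connected.

Let $K$ be the complex of non-separating systems of ungraded arcs from the puncture $x$ to the puncture $y$. It is the quotient of Harer's complex, with one point on each of the two circles, by the two boundary twists. An arc and its image under one such twist have a common neighbour, and the resulting path projects to a null-homotopic loop. So every loop in $K$ lifts to a loop up to homotopy, and $K$ is $1$-connected.

For $\sigma\in K$, let $X_\sigma\subset\B(x,y)$ consist of the systems $A$ for which $A\cup\sigma$ is a non-separating system. Cut along $\sigma$ and let $s$ be one side of one of its arcs. The proof of (1) shows that $X_\sigma$ has cones. The cut surface has genus at least $g-\dim\sigma$, because the first arc joins distinct punctures. So $X_\sigma$ is $(k-\dim\sigma)$-connected by Proposition~\ref{pp:cone}.

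Itineraries exist as in the proof of Proposition~\ref{pp:cone}, by Harer's theorem on the complement of a vertex or an edge of $\B(x,y)$. Lemma~\ref{lem:glue} finishes the proof.
\end{proof}

%=========================================================
\section{On fundamental groups of moduli spaces}\label{sec:mero}
%=========================================================
\subsection{Cutting along strips}

A horizontal trajectory is \emph{generic} if both of its ends tend to poles. Let $\phi\in\Q(\lambda)$, and suppose that trajectories of $\phi$ tend to a puncture $x$. Then they are transverse to small circles around $x$, so near $x$ the horizontal field is canonically homotopic to the radial one. Composing with the given homotopy from $\lambda$, we get a number $t_\phi(x)\in\ZZ$ of half-turns. With these tags, every generic trajectory is a graded arc.

Let $A$ be a non-empty non-separating system of graded arcs. Let $U_A\subset\Q(\lambda)$ be the open set where every arc of $A$, with its tags, is isotopic to a generic trajectory. Each such arc determines a unique horizontal strip.

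Cutting along $A$ gives a weighted DMSp with non-empty boundary and \emph{the same decorations}. Each arc gives two new boundary segments. The quantity $2g+b+p$ drops by $|A|$.

Rotate $\lambda$ through $\pi\theta$, where the real function $\theta$ vanishes on $\partial S$, equals the tag near each tagged puncture, and makes the field tangent to $A$. Such a $\theta$ exists because the arcs are graded, and it is unique up to homotopy. Cutting along $A$ and attaching a standard half-plane along each new boundary segment gives a grading $\lambda_A$ of the cut surface.

\begin{lemma}\label{lem:cut}
The spaces $U_A$ and $\Q(\lambda_A)$ are weakly homotopy equivalent.
\end{lemma}
\begin{proof}
Let $\tilde U_A$ be the space of $\phi\in U_A$ with a choice of one trajectory in the strip of each $a\in A$. The map $\tilde U_A\to U_A$ is a submersion whose fibres are products of open intervals.

Cut along the chosen trajectories and glue a half-plane to each new side. Near each boundary component, the result is a cyclic union of half-planes and half-strips, which is the flat model of a higher order pole. We obtain a point $\phi'\in\Q(\lambda_A)$.

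Conversely, $\phi'$ has a maximal open horizontal half-plane at each boundary segment. To recover a point of $\tilde U_A$, choose a horizontal line in each of the two half-planes belonging to $a$, discard what lies beyond these lines, and glue the lines by an isometry. The choices are two heights and one shift for each arc. So $\tilde U_A\to\Q(\lambda_A)$ is a submersion with fibres $(\RR_{>0}^2\times\RR)^A$. Apply Lemma~\ref{lem:Weiss} to both maps.
\end{proof}

\subsection{Tame differentials}

A differential with a pole of order at least two is \emph{tame} if it has at most one horizontal saddle trajectory and no recurrent trajectory. Saddle-free differentials are tame. They are dense, since only countably many directions contain a saddle connection. We use the following form of the walls-have-ends property, which extends \cite[Prop.~5.8]{BS} to zeros of arbitrary order.

\begin{theorem}[{\cite[Cor.~4.3]{BMQS}}]\label{thm:walls}
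In a stratum with a pole of order at least three, every path between tame differentials is homotopic, relative to its endpoints, to a path of tame differentials.
\end{theorem}

\begin{lemma}\label{lem:matroid}
Let $\phi$ be tame and $g\ge2$. Then the non-separating systems of strips of $\phi$ form a non-empty connected simplicial complex.
\end{lemma}
\begin{proof}
Cut along one trajectory in every strip. Each piece retracts onto a zero or onto the saddle trajectory, possibly with a punctured disc attached. So all pieces have genus zero.

The non-separating systems of strips are the independent sets of the cographic matroid of the dual graph. The complement of a basis consists of the pieces glued along a tree, and so has genus zero. Hence the matroid has rank at least $g\ge2$. The independence complex of such a matroid is connected.
\end{proof}

\subsection{The kernel of the AJ map as the fundamental group}

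\begin{theorem}\label{thm:mero}
Let $\partial S\ne\emptyset$. If $g=0$ or $n\ge\min\{2g+2,16\}$, then every $\Q(\lambda)$ is $1$-connected.
\end{theorem}
\begin{proof}
If $g=0$ or $n\ge2g+2$, use Lemma~\ref{lem:bundle} and Theorem~\ref{thm:Lef}. For $n\ge16$, this covers all $g\le7$. So let $n\ge16$ and $g\ge8$, and argue by induction on $2g+b+p$.

We apply Lemma~\ref{lem:glue}(2) with $X=\Q(\lambda)$, $K=\A$ and $X_A=U_A$. The complex $\A$ is $1$-connected by Proposition~\ref{pp:complexes}. Each $U_A$ is $1$-connected by Lemma~\ref{lem:cut} and induction. By Lemma~\ref{lem:matroid}, every tame differential lies in some $U_a$, so every component of $X$ meets some $U_a$.

By Theorem~\ref{thm:walls}, any loop is homotopic to a loop of tame differentials. Subdivide the latter into paths lying in sets $U_a$. At each subdivision point, Lemma~\ref{lem:matroid} joins the two arcs by an edge path of strips of that differential. This gives an itinerary. Hence $\Q(\lambda)$ is $1$-connected.
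\end{proof}

Together with Proposition~\ref{pp:equiv}, this proves Theorem~\ref{thm:1}.

%=========================================================
\section{On holomorphic Abelian differentials}\label{sec:ab}
%=========================================================

In this section $S$ is closed and unpunctured, $n\ge16$, and $\lambda$ is orientable. Since $n\le2g-2$, we have $g\ge9$. Fix an orientation of $\lambda$. Then each point of $\Q(\lambda)$ is the square of a distinguished Abelian differential $\omega$.

\subsection{Closed transversals}

A \emph{transversal} is a simple closed curve that avoids the zeros and is transverse to the horizontal foliation. We orient it upwards. It has a non-zero period, so it is non-separating, and it is naturally a graded curve. For a simplex $C$ of $\C$, let $V_C\subset\Q(\lambda)$ be the open set where $C$, with its gradings, is realized by disjoint transversals.

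Use the gradings to make $\lambda$ transverse to $C$. Cut along $C$ and collapse the new boundary circles to punctures. We obtain a weighted DMSp of genus $g-|C|$ with a grading $\lambda_C$. Each $c\in C$ gives a source $c^+$ and a sink $c^-$. Every arc from a source to a sink has even winding number.

Let $R_C\subset\Q(\lambda_C)$ be the locus where trajectories tend to all the punctures, with tags zero, and where
\begin{equation}\label{eq:res}
 \rho(c^+)=\rho(c^-)\qquad\text{for all }c\in C.
\end{equation}
Here $\rho$ is the period of $\omega$ along a small upward circle around the puncture.

\begin{lemma}\label{lem:graft}
The spaces $V_C$ and $R_C$ are weakly homotopy equivalent.
\end{lemma}
\begin{proof}
Let $W_C\subset V_C$ be the locus where the curves of $C$ are core curves of cylinders. Cut along the transversals and insert annuli of horizontal width $t\ge0$. In period coordinates this is motion along a straight line, in a direction depending only on $C$. So it is independent of the representatives, and defines a continuous semiflow on $V_C$ that preserves $W_C$. For large $t$ the annuli contain closed geodesics, uniformly on compact sets. Hence $W_C\to V_C$ is a weak equivalence.

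Now choose a closed geodesic in each cylinder, cut along it and attach half-infinite cylinders. This gives a point of $R_C$. The construction is reversed by choosing two heights and a real twist parameter for each $c$. We conclude as in Lemma~\ref{lem:cut}.
\end{proof}

Let $A$ be a non-empty non-separating system of graded arcs from sources to sinks, with tags zero. Regard an arc from $c_1^+$ to $c_2^-$ as a directed edge from $c_1$ to $c_2$. This makes $A$ a directed graph with vertex set $C$.

\begin{lemma}\label{lem:real}
If this graph is strongly connected, then $R_C\cap U_A$ is $1$-connected.
\end{lemma}
\begin{proof}
We repeat the proof of Lemma~\ref{lem:cut} with the conditions \eqref{eq:res} imposed. Fix a differential $\phi'$ on the cut surface. For each arc $a$, combine the shift and the sum of the two heights into a complex number $u_a$ with $\operatorname{Im}u_a>0$. The period $\rho$ at a puncture is a constant plus the sum of the $u_a$ over the incident arcs.

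So \eqref{eq:res} reads $\partial u=\beta$, where $\partial$ is the boundary map of the graph and $\beta\in\CC^C$ depends on $\phi'$. The entries of $\beta$ sum to zero by the residue theorem. Since the graph is connected, the system has a solution. Strong connectivity provides a circulation that is positive on every edge. Adding a large imaginary multiple of it gives a solution with all $\operatorname{Im}u_a>0$.

The fibres over $\phi'$ are therefore non-empty and convex, and the map is still a submersion. So $R_C\cap U_A$ is weakly equivalent to $\Q((\lambda_C)_A)$. The cut surface has boundary and $n\ge16$ decorations, so Theorem~\ref{thm:mero} applies.
\end{proof}

\begin{proposition}\label{pp:VC}
The space $V_C$ is $1$-connected if $|C|=1$, connected if $|C|=2$, and non-empty if $|C|=3$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:graft} we may work with $R_C$. It is stable under small rotations, so saddle-free differentials are dense in it.

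\emph{Case $|C|=3$.} Proposition~\ref{pp:complexes}(3), used three times, gives a directed $3$-cycle of graded arcs. Apply Lemma~\ref{lem:real}.

\emph{Case $C=\{c_1,c_2\}$.} A saddle-free point of $R_C$ is decomposed into strips from sources to sinks. Since the surface is connected, some strip joins $c_1$ to $c_2$ or $c_2$ to $c_1$. By \eqref{eq:res}, the total widths in the two directions agree. So both kinds of strip occur.

Fix a vertex $a$ of $\B(c_1^+,c_2^-)$. Let $K$ be the complex $\B(c_2^+,c_1^-)$ of the surface cut along $a$. It is connected, because the genus is $g-2\ge5$. The sets $R_C\cap U_{a\cup\sigma}$, for $\sigma\in K$, are connected by Lemma~\ref{lem:real}. By Lemma~\ref{lem:glue}(1), $R_C\cap U_a$ is connected.

Next apply Lemma~\ref{lem:glue}(1) to $R_C$, with the connected complex $\B(c_1^+,c_2^-)$. For an edge $\sigma$, the set $R_C\cap U_\sigma$ is non-empty. Indeed, we can add an arc from $c_2^+$ to $c_1^-$ by Proposition~\ref{pp:complexes}(3), and then use Lemma~\ref{lem:real}. Thus $R_C$ is connected.

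\emph{Case $C=\{c\}$.} The complex $\B(c^+,c^-)$ is $1$-connected, because $g-1\ge8$. The sets $R_C\cap U_A$ are $1$-connected by Lemma~\ref{lem:real}.

Every point of $R_C$ has a strip from $c^+$ to $c^-$, by Poincar\'e recurrence on the glued finite area surface. Such a strip is non-separating, as it joins distinct punctures. So the sets $U_a$ cover $R_C$. Subdivide a loop accordingly and perturb the subdivision points to be saddle-free. Lemma~\ref{lem:matroid} then provides an itinerary, and Lemma~\ref{lem:glue}(2) applies.
\end{proof}

\subsection{Surgery on transversals}

\begin{lemma}\label{lem:surgery}
Suppose that $\omega$ has no horizontal saddle connection. Then any two transversals $c$ and $c'$ are joined by a sequence of transversals in which consecutive terms are disjoint and form a non-separating pair.
\end{lemma}
\begin{proof}
The horizontal foliation is minimal. A simple closed curve made of upward arcs and leaf segments can be perturbed to a transversal, and we do so without comment. Put $c$ and $c'$ in general position, with $j$ crossings.

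Let $j=1$. Cutting along $c\cup c'$ gives a surface whose boundary consists of a left side and a right side, both transverse to the foliation. Following leaves defines an interval exchange from the left side to the right side. It is discontinuous at the incoming separatrices of the zeros, so it does not preserve the order.

Choose leaves $\ell_1$ and $\ell_2$ such that $\ell_1$ is below $\ell_2$ on the left and above $\ell_2$ on the right. Go up the left side from $\ell_1$ to $\ell_2$, along $\ell_2$, up the right side to $\ell_1$, and back along $\ell_1$. Pushing this curve inwards gives a transversal $c''$ disjoint from $c\cup c'$. Its homology class is non-zero, and it has zero intersection with both $c$ and $c'$. So it is not homologous to $\pm c$ or $\pm c'$. Thus $c,c'',c'$ is the required sequence.

Let $j=0$. By minimality there are leaf segments from $c$ to $c'$ and from $c'$ to $c$ whose interiors miss $c\cup c'$. Joining them by upward arcs of $c$ and $c'$ gives a transversal that crosses each curve once. Now use the case $j=1$.

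Let $j\ge2$. Take an arc of $c'$ between consecutive crossings and close it up by an upward arc of $c$. The resulting transversal crosses $c$ at most once and $c'$ at most $j-1$ times. We conclude by induction on $j$.
\end{proof}

\begin{theorem}\label{thm:ab}
The space $\Q(\lambda)$, and hence $\V(\bar\lambda)$, is $1$-connected.
\end{theorem}
\begin{proof}
Every $\omega$ has a transversal: close up a first return of the vertical flow to a short horizontal interval. So the open sets $V_c$ cover $\Q(\lambda)$. Subdivide a loop accordingly, and perturb the subdivision points to have no horizontal saddle connection. Lemma~\ref{lem:surgery} gives an itinerary in $\C$. The theorem follows from Lemma~\ref{lem:glue}(2), Proposition~\ref{pp:complexes}(2) and Proposition~\ref{pp:VC}.
\end{proof}

%=========================================================
\section{On higher homotopy groups}
%=========================================================
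\subsection{Failure of contractibility}

\begin{theorem}\label{thm:Stein}
If $g\ge1$, then $\V(\lambda)$ does not have the integral homology of a point.
\end{theorem}
\begin{proof}
Choose $g$ disjoint one-holed tori. By (W1), choose in each a non-separating curve of winding number zero. Complete these curves and the boundaries of the tori to a pants decomposition. It has $r=3g-3+N$ curves, and each of them is separating or has winding number zero. By (W1), the group $G\cong\ZZ^r$ generated by their Dehn twists preserves $\lambda$.

The horocyclic coordinates of \cite{Kra} embed $\T_{g,N}$ as a domain in $\CC^r$, with $G$ acting by translations along the coordinate axes. This domain is pseudoconvex by \cite{BE}. So $\T_{g,N}/G$ is a locally pseudoconvex domain in $(\CC^*)^r$, and it is Stein by \cite{DG}.

Its closed submanifold $\V(\lambda)/G$ is then Stein, of complex dimension less than $r$. Therefore $H_r(\V(\lambda)/G)=0$. If $\V(\lambda)$ were acyclic, this group would be $H_r(G)=\ZZ$.
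\end{proof}

When $\V(\lambda)$ is $1$-connected, it is homotopy equivalent to the universal cover of the stratum component, whether projectivized or not (Lemma~\ref{lem:bundle}). This proves Theorem~\ref{thm:3}.

For Corollary~\ref{cor:stab}, note that a DMSp with simple zeros has $n\ge4g-1$. For $g\ge1$ this is at least $2g+1$, so $\Q(\lambda)$ is connected by Theorem~\ref{thm:Lef}. Hence $\Stab^\circ\cong\Q(\lambda)$, and Theorems~\ref{thm:Lef} and~\ref{thm:Stein} apply. For $g=0$, the space $\Q(\lambda)\simeq\T_{0,N}$ is contractible.

\subsection{The principal stratum}\label{sec:principal}

\begin{proof}[Proof of Theorem~\ref{thm:4}]
The vanishing is Theorem~\ref{thm:Lef} with $n=4g-4$. Put $e=2g-2$ and $k=e-2\ge2$.

\emph{Step 1: a cohomology class.}
Let $\mathcal O$ be the space of $X\in\T_g$ with $2e$ distinct ordered points such that $\sum z_i\sim2K_X$. It is a covering of the projectivized stratum. Let $Z\subset\mathcal O$ be the closed locus where $z_1+\dots+z_e\sim K_X$.

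Its points are products of two Abelian differentials. So $Z$ is a submanifold, submersive over $\T_g$, of complex codimension $(3g-4)-2(g-1)=g-2$. It defines a class in $H^k(\mathcal O;\QQ)$. It suffices to find a $k$-sphere in $\mathcal O$ with non-zero intersection number with $Z$.

\emph{Step 2: a local model.}
Fix $X$ and an Abelian differential $\omega$ with simple zeros $x_1,\dots,x_e$. Choose local coordinates with $\omega=u_j\,du_j$ near $x_j$. For a $1$-form $\eta$ or a quadratic differential $\psi$, write $\eta_j$ or $\psi_j$ for its coefficient at $x_j$.

Let $L$ be a complement to $\omega H^0(K_X)$ in $H^0(K_X^2)$. It has dimension $e-1$. By the residue theorem for $\psi/\omega$, the map $\psi\mapsto(\psi_j)$ identifies $L$ with the hyperplane $\sum\psi_j=0$. Put
\[
 Y=\Big\{s\in(\CC^*)^e:\sum s_j^2=0\Big\},\qquad
 \Pi=\{(\eta_j):\eta\in H^0(K_X)\}\subset\CC^e .
\]
By the residue theorem for $\eta^2/\omega$, the subspace $\Pi$ is isotropic. Its dimension is $g-1=e/2$, so it is maximal isotropic.

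For $s\in Y$, let $\psi^s\in L$ have coefficients $-s_j^2$. For small $\epsilon>0$, the differential $\omega^2+\epsilon^2\psi^s$ has simple zeros at $u_j=\pm\epsilon s_j+O(\epsilon^2)$. Label the $+$ zero $z_j$ and the $-$ zero $z_{e+j}$. On any relatively compact open subset of $Y$, this defines a map $f_\epsilon$ to $\mathcal O$.

The points of $Z$ over $X$ that are close to this family have the form
\[
 (\omega'-\eta)(\omega'+\eta)=\omega'^2-\eta^2,
\]
with $z_1,\dots,z_e$ the zeros of the first factor. Here $\omega'$ is close to $\omega$, and $\eta$ is a small element of a fixed complement to $\CC\omega$.

At $(\omega,0)$, the derivative of this expression in $\omega'$ maps isomorphically onto $\omega H^0(K_X)$. By the implicit function theorem, the condition $\omega'^2-\eta^2\in\omega^2+L$ is transverse and determines $\omega'=\omega+O(|\eta|^2)$. The corresponding parameter satisfies $\epsilon s_j=\eta_j+O(|\eta|^2)$. So $f_\epsilon$ is transverse to $Z$, and $f_\epsilon^{-1}(Z)$ converges smoothly to $\Pi\cap Y$ as $\epsilon\to0$. It now suffices to find a $k$-sphere in $Y$ with non-zero intersection number with $\Pi$.

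\emph{Step 3: the sphere.}
We have $Y\cong\bar Y\times\CC^*$, where $\bar Y$ is the complement of the coordinate hyperplanes in the smooth quadric $\bar Q\subset\PP^{e-1}$ of dimension $k$. The group $\{\pm1\}^e$ acts by sign changes. Let $\chi$ be the character given by the product of the signs.

Each reflection exchanges the two rulings of $\bar Q$. So the $\chi$-component of $[\PP\Pi]\in H^k(\bar Q;\QQ)$ is non-zero. Each coordinate stratum of $\bar Q\setminus\bar Y$ is fixed pointwise by a reflection. So restriction to $\bar Y$ is an isomorphism on $\chi$-components. Hence some $\alpha\in H_k(\bar Y;\QQ)^\chi$ pairs non-trivially with $\PP\Pi$.

Squaring the coordinates makes $\bar Y$ a covering of the complement of $e$ generic hyperplanes in $\PP^k$. By Hattori's theorem \cite{Hat}, the inclusion $\bar Y\subset(\CC^*)^{e-1}$ is therefore $k$-connected. The relative Hurewicz theorem shows that the kernel of $H_k(\bar Y)\to H_k((\CC^*)^{e-1})$ consists of spherical classes.

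Sign changes act trivially on the homology of the torus. So $\alpha$ maps to zero there, and a non-zero multiple of $\alpha$ is represented by a sphere.
\end{proof}

\appendix
%=========================================================
\section{Example: the torus with three zeros}
%=========================================================

The following uses the localization argument for arrangements, as in \cite{CHQY1}.

\begin{proposition}\label{pp:torus}
Let $\sw$ have genus one, one boundary component, no punctures and three decorations, of any weights. Then \eqref{eq:ses} is not exact for some component. In particular, it is not exact for the signature $(1,1,1,-3)$.
\end{proposition}
\begin{proof}
Put the pole at $0\in\CC/\Lambda$, and let
\[
 W=\{z\in\CC^3: z_i\notin\Lambda,\ z_i-z_j\notin\Lambda\text{ for }i\ne j\},\qquad
 W_0=W\cap\Big\{\sum k_iz_i=0\Big\}.
\]
The pair $(W,W_0)$ is independent of $\Lambda$, up to a real-linear isomorphism. By Step 2 in the proof of Theorem~\ref{thm:Lef}, one of the marked strata is therefore the product of $\T_{1,1}$ with the preimage of $W_0$ in the universal cover of $W$. By Lemma~\ref{lem:bundle} and Proposition~\ref{pp:equiv}, it suffices to show that $\pi_1W_0\to\pi_1W$ is not injective.

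Let $W'\supset W$ be the complement of the six planes $z_i=0$ and $z_i=z_j$. Put $W_0'=W'\cap\{\sum k_iz_i=0\}$. No non-empty partial sum of the $k_i$ vanishes. So in $\PP^2$ the line $\sum k_iz_i=0$ meets the six lines in six distinct points. Hence $\pi_1W_0'\cong F_5\times\ZZ$, and this group surjects onto $\pi_1W'$ by Zariski's theorem.

The group $\pi_1W'$ is the pure braid group on four strands, which contains $\ZZ^3$. The group $F_5\times\ZZ$ does not. So the surjection has a non-trivial kernel.

By scaling, we can represent a non-trivial element of the kernel, and its null-homotopy in $W'$, inside a small ball around the origin. There $W$ and $W'$ coincide. The loop is thus trivial in $W$. It is non-trivial in $W_0'$, and hence in $W_0\subset W_0'$.
\end{proof}

%=========================================================
\begin{thebibliography}{BCGGM}
\bibitem[BCGGM]{BCGGM} M.~Bainbridge, D.~Chen, Q.~Gendron, S.~Grushevsky and M.~M\"oller, Strata of $k$-differentials, \emph{Algebr. Geom.} 6 (2019).
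\bibitem[BMQS]{BMQS} A.~Barbieri, M.~M\"oller, Y.~Qiu and J.~So, Quadratic differentials as stability conditions: collapsing subsurfaces, \emph{J. Reine Angew. Math.} (2024), arXiv:2212.08433.
\bibitem[BE]{BE} L.~Bers and L.~Ehrenpreis, Holomorphic convexity of Teichm\"uller spaces, \emph{Bull. Amer. Math. Soc.} 70 (1964).
\bibitem[BS]{BS} T.~Bridgeland and I.~Smith, Quadratic differentials as stability conditions, \emph{Publ. Math. IH\'ES} 121 (2015).
\bibitem[CS]{CS} A.~Calderon and N.~Salter, Framed mapping class groups and the monodromy of strata of abelian differentials, \emph{J. Eur. Math. Soc.} 25 (2023).
\bibitem[CHQY1]{CHQY1} D.~Chen, J.~Huang, Y.~Qiu and F.~Yu, Non-asphericity of strata of genus-one differentials and stability spaces, arXiv:2606.24135.
\bibitem[CHQY2]{CHQY2} D.~Chen, J.~Huang, Y.~Qiu and F.~Yu, Non-asphericity of strata of Abelian differentials: fundamental groups and Smith theory, arXiv:2612.02401.
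\bibitem[CHQ]{CHQ} M.~Christ, F.~Haiden and Y.~Qiu, Perverse schobers, stability conditions and quadratic differentials, preprint (2023).
\bibitem[DG]{DG} F.~Docquier and H.~Grauert, Levisches Problem und Rungescher Satz f\"ur Teilgebiete Steinscher Mannigfaltigkeiten, \emph{Math. Ann.} 140 (1960).
\bibitem[DL]{DL} I.~Dolgachev and A.~Libgober, On the fundamental group of the complement to a discriminant variety, Lecture Notes in Math. 862, Springer, 1981.
\bibitem[Fo]{Fo} O.~Forster, \emph{Lectures on Riemann surfaces}, Springer, 1981.
\bibitem[GRW]{GRW} S.~Galatius and O.~Randal-Williams, Homological stability for moduli spaces of high dimensional manifolds.~I, \emph{J. Amer. Math. Soc.} 31 (2018).
\bibitem[Gi]{Gi} R.~Giannini, Monodromy kernels for strata of translation surfaces, \emph{Int. Math. Res. Not.} (2024).
\bibitem[GM]{GM} M.~Goresky and R.~MacPherson, \emph{Stratified Morse theory}, Springer, 1988.
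\bibitem[Har]{Har} J.~Harer, Stability of the homology of the mapping class groups of orientable surfaces, \emph{Ann. of Math.} 121 (1985).
\bibitem[HV]{HV} A.~Hatcher and K.~Vogtmann, Tethers and homology stability for surfaces, \emph{Algebr. Geom. Topol.} 17 (2017).
\bibitem[Hat]{Hat} A.~Hattori, Topology of $\CC^n$ minus a finite number of affine hyperplanes in general position, \emph{J. Fac. Sci. Univ. Tokyo} 22 (1975).
\bibitem[KQ]{KQ} A.~King and Y.~Qiu, Cluster exchange groupoids and framed quadratic differentials, \emph{Invent. Math.} 220 (2020).
\bibitem[KZ]{KZ} M.~Kontsevich and A.~Zorich, Lyapunov exponents and Hodge theory, arXiv:hep-th/9701164.
\bibitem[Kra]{Kra} I.~Kra, Horocyclic coordinates for Riemann surfaces and moduli spaces.~I, \emph{J. Amer. Math. Soc.} 3 (1990).
\bibitem[Q]{Q} Y.~Qiu, Moduli spaces of quadratic differentials: Abel-Jacobi map and deformation, arXiv:2403.10265.
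\bibitem[Sal]{Sal} N.~Salter, preprint (2025) on fundamental groups of strata with many simple zeros; quoted here from \cite{CHQY2}, where it is reference [Sal25].
\bibitem[Sh]{Sh} I.~Shimada, Fundamental groups of algebraic fiber spaces, \emph{Comment. Math. Helv.} 78 (2003).
\bibitem[So]{So} J.~So, Fundamental groups of genus-$0$ quadratic differential strata via exchange graphs, arXiv:2603.07565.
\bibitem[V]{V} W.~Veech, Flat surfaces, \emph{Amer. J. Math.} 115 (1993).
\bibitem[Wah]{Wah} N.~Wahl, Homological stability for mapping class groups of surfaces, in \emph{Handbook of Moduli}, Vol.~III, 2013.
\bibitem[Waj]{Waj} B.~Wajnryb, Artin groups and geometric monodromy, \emph{Invent. Math.} 138 (1999).
\bibitem[Wal]{Wal} K.~Walker, Quotient groups of the fundamental groups of certain strata of the moduli space of quadratic differentials, arXiv:0802.1005.
\end{thebibliography}

\end{document}
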